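\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ii}{\mathrm i}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}

\title{Eigenvalues of Hypoelliptic Brownian Motions\\ on the General Linear Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian motions on $GL_N(\C)$ with an arbitrary drift and a possibly very degenerate noise. Under a quantitative form of H\"ormander's bracket condition, we show that convergence in $*$-distribution implies convergence in probability of the empirical eigenvalue distribution to the Brown measure of the limit, for every initial condition. We also show that the large-$N$ and long-time limits of the Lyapunov spectrum commute. The first statement was known for unitarily invariant noise, by the solution of Biane's conjecture due to Brailovskaya--Cook--Kemp--Parraud. It now covers noise carried by the edges of an expander graph, and equations with deterministic coefficients driven by a number of scalar Brownian motions that does not grow with $N$. In particular, for groups with property (T) or $(\tau)$, the Brown measure of a Brownian motion on the group algebra, driven by a large enough ball, is approximated along finite quotients.
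\end{abstract}

{\small\noindent\textit{Mathematics Subject Classification:} 60B20, 46L54, 60H10, 32U05, 37H15.}

\section{Introduction}

\paragraph*{Multiplicative Brownian motions.} Let $H_t,\tilde H_t$ be independent Hermitian Brownian motions of size $N$, with entries of variance $t/N$, and let $Z_t=e^{\ii\theta}(aH_t+\ii b\tilde H_t)$. With $\lambda=a^2+b^2>0$ and $\tau=\lambda-e^{2\ii\theta}(a^2-b^2)$, the equation
\begin{equation}\label{DHK}
dG_t=G_t\Big(\ii\,dZ_t-\frac{\lambda-\tau}{2}\,dt\Big),\qquad G_0=I,
\end{equation}
defines the unitarily invariant Brownian motions on $GL_N(\C)$ of Driver, Hall and Kemp \cite{DHK1}.

\paragraph*{Large-$N$ limits.} Biane \cite{Biane} initiated the study of such processes as $N\to\infty$. They converge in $*$-distribution to free multiplicative Brownian motions $g_{\lambda,\tau}(t)$ \cite{Cebron,Kemp,BCC}, and Banna, Capitaine and C\'ebron \cite{BCC} proved that the convergence is strong. Since $G_t$ is not normal in general, neither statement determines the limit of its empirical eigenvalue distribution. The expected limit was the Brown measure of $g_{\lambda,\tau}(t)$, computed in \cite{DHK2,HH}, and the question was still open in \cite{BCC}.

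\paragraph*{Convergence of eigenvalues.} Brailovskaya, Cook, Kemp and Parraud \cite{BCKP} have since settled it, with almost sure convergence and general initial conditions. There are related theorems for random walks with bi-invariant steps \cite{Lima} and for polynomials in Ginibre and GUE matrices \cite{Han,CKMYZ}. Like \'Sniady's regularization theorem \cite{Sniady}, all these proofs use a noise with about $N^2$ independent components to keep the small singular values under control.

The situation is quite different when the matrices come from deterministic representations of a group. The Brown measure of an element of the group algebra need not be approximated along finite quotients \cite{Bosch}, and the approximation of Fuglede--Kadison determinants is a well-known difficulty in the theory of $L^2$-invariants \cite[Chapter 13]{Luck}. We show that Brownian motion regularizes the spectrum in this setting too. A few directions of noise are enough, because a multiplicative process also moves along their commutators.

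\paragraph*{The model.} Let $A,B_1,\dots,B_k\in M_N(\C)$ be deterministic, and let $W^1,\dots,W^k$ be independent real Brownian motions. We consider the general left-invariant diffusion on $GL_N(\C)$, given by the It\^o equation
\begin{equation}\label{model}
dG_t=G_t\Big(A\,dt+\sum_{i=1}^kB_i\,dW^i_t\Big),\qquad G_0=I.
\end{equation}
We always choose the unit of time so that
\begin{equation}\label{norm}
\|A\|\le1,\qquad \sum_iB_iB_i^*\le I,\qquad \sum_iB_i^*B_i\le I.
\end{equation}
Write $\tr=\frac1N\Tr$ and $\|X\|_p=(\tr|X|^p)^{1/p}$. For a word $J=(i_1,\dots,i_m)$ and orthogonal projections $P,Q$, set
\[
B_J=[B_{i_m},[\dots,[B_{i_2},B_{i_1}]\dots]],\qquad \Sigma_m(P,Q)=\sum_{|J|=m}\|PB_JQ\|_2^2 .
\]
We say that the \emph{bracket condition} $\mathrm H(n_0)$ holds if, for every integer $n\ge n_0$,
\begin{equation}\label{H}
\tr P\ge n^{-4}\ \text{ and }\ \tr Q\ge n^{-4}\quad\Longrightarrow\quad \max_{1\le m\le n}\Sigma_m(P,Q)\ge e^{-n^2}.
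\end{equation}
If the $B_i$ generate $\mathfrak{gl}_N(\C)$ as a complex Lie algebra, this holds for some $n_0$ by compactness. We will ask that $n_0$ be independent of $N$.

\paragraph*{Results.} For $\eta\ge0$, put
\[
f_\eta(X)=\tfrac12\tr\log\big(|X-I|^2+\eta^2\big),\qquad\text{so that}\qquad f_0(X)=\tfrac1N\log|\det(X-I)|.
\]
Our main theorem bounds the total contribution of the small singular values to the determinant. The bound involves neither the dimension, nor the number of noises, nor the initial condition.

\begin{theorem}\label{main}
Assume \eqref{norm} and $\mathrm H(n_0)$, and let $t>0$. There is a constant $C$, depending only on $n_0$ and $t$, such that for every $X\in M_N(\C)$ and $0<\eta\le1/2$,
\[
0\le \E\big[f_\eta(XG_t)-f_0(XG_t)\big]\le C\,\big(\log(1/\eta)\big)^{-1/3}.
\]
\end{theorem}

\begin{cor}\label{esd}
Let $G^N$ be Brownian motions on $GL_N(\C)$ satisfying \eqref{norm} and $\mathrm H(n_0)$ with a fixed $n_0$. Let $X^N$ be any random matrix independent of $G^N$, and let $t>0$. Assume that $X^NG^N_t$ converges in $*$-distribution, in probability, to a possibly random element $y$ of a tracial $W^*$-probability space $(\mathcal A,\varphi)$.

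Then the empirical eigenvalue distribution of $X^NG_t^N$ converges weakly, in probability, to the Brown measure of $y$. Moreover, for every $z\ne0$, $|\det(X^NG^N_t-z)|^{1/N}$ converges in probability to the Fuglede--Kadison determinant $\det_\varphi(y-z)$.
\end{cor}

The qualitative H\"ormander condition would not be enough here, as Section \ref{counter} shows.

The uniformity in $X$ also gives access to long times. Let $\gamma_1\ge\dots\ge\gamma_N$ be the Lyapunov exponents of $G$. In isotropic models their large-$N$ behaviour follows from exact formulas \cite{Newman,Kargin}. The next statement needs no symmetry.

\begin{cor}\label{lyap}
Assume \eqref{norm} and $\mathrm H(n_0)$. For all $1\le p\le N$ and $t\ge1$,
\[
0\le\frac1{Nt}\,\E\log\|{\wedge}^pG_t\|-\frac{\gamma_1+\dots+\gamma_p}{N}\le\frac{C(n_0)}t .
\]
\end{cor}

Thus the limits $N\to\infty$ and $t\to\infty$ can be exchanged whenever the first one exists at fixed times.

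The bracket condition follows from a spectral gap in two settings.

\emph{Graphs.} Consider a graph on $N$ vertices, with a loop at each vertex and no multiple edges, in which each vertex has $d$ neighbours, itself included. Let $\mathsf P$ be its adjacency matrix divided by $d$. We call it a \emph{$\kappa$-expander} if $\mathsf P$ has norm at most $\kappa<1$ on vectors of mean zero. The \emph{$(\lambda,\tau)$-Brownian motion of the graph} is defined by \eqref{DHK}, where now the $(x,y)$ entries of $H_t$ and $\tilde H_t$ have variance $t\,\mathsf P(x,y)$.

\emph{Representations.} Let $\Gamma$ be a group with a finite symmetric generating set $S$ containing the identity, so that $S^R$ is the ball of radius $R$. A unitary representation $\pi$ on $\C^N$ is a \emph{quantum $\kappa$-expander} if
\begin{equation}\label{Phi}
\Phi(X)=\frac1{|S|}\sum_{s\in S}\pi(s)X\pi(s)^*
\end{equation}
satisfies $\|\Phi(X)\|_2\le\kappa\|X\|_2$ for all traceless $X$, where $\kappa<1$.

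\begin{theorem}\label{examples}
Condition $\mathrm H(n_0)$ holds in each of the following cases.
\begin{enumerate}
\item[(a)] $\sum_i|\langle u,B_iv\rangle|^2\ge c/N$ for all unit vectors $u,v$. Here $n_0=n_0(c)$.
\item[(b)] $G$ is the $(1,\tau)$-Brownian motion of a $\kappa$-expander graph. Here $n_0=n_0(\kappa)$.
\item[(c)] $\pi$ is a quantum $\kappa$-expander of dimension $N\ge N_0$, and each $\pi(\gamma)$, $\gamma\in S^R$, can be written $\sum_ic_iB_i$ with $\sum_i|c_i|\le C_2$. Here $R$ and $N_0$ are suitable constants depending only on $(\Gamma,S,\kappa)$, and $n_0=n_0(\Gamma,S,\kappa,C_2)$.
\end{enumerate}
\end{theorem}

Case (a) contains \eqref{DHK}, and also the standard Brownian motions on $GL_N(\mathbb R)$, $U(p,q)$ and the symplectic groups. The other two cases lead to the following statements.

\begin{cor}\label{graphs}
Let $G^N$ be the $(\lambda,\tau)$-Brownian motions of any sequence of $\kappa$-expander graphs whose degrees tend to infinity, however slowly. For $t>0$, the empirical eigenvalue distribution of $G^N_t$ converges weakly, in probability, to the Brown measure of $g_{\lambda,\tau}(t)$.
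\end{cor}

\begin{cor}\label{groups}
Let $\Gamma$ be infinite, and let $\pi_N$ be a sequence of finite-dimensional unitary representations with $\tr\pi_N(\gamma)\to0$ for $\gamma\neq e$. Assume that the operators \eqref{Phi} have norm at most $\kappa<1$ on the orthogonal complement of the commutant of $\pi_N$. Let $R$ be large enough in terms of $(\Gamma,S,\kappa)$, let $g_0,a\in\C\Gamma$ be arbitrary, and let
\[
dg_t=g_t\Big(a\,dt+\sum_{\gamma\in S^R}\gamma\,dW_t^\gamma\Big).
\]
Then, for $t>0$, $g_t\in\ell^1(\Gamma)$ almost surely, and the empirical eigenvalue distribution of $\pi_N(g_t)$ converges weakly, in probability, to the Brown measure of $g_t$ in the group von Neumann algebra.
\end{cor}

The gap assumption is automatic if $\Gamma$ has property (T). It also holds for the regular representations of finite quotients with property $(\tau)$, such as $SL_2(\mathbb Z)\to SL_2(\mathbb F_p)$; see \cite{Lub}. In Corollary \ref{groups}, the same finitely many scalar Brownian motions serve in all dimensions.

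Our conclusions hold in probability, whereas those of \cite{BCKP} for \eqref{DHK} are almost sure. We do not treat general polynomials in $G_t$ and $G_t^*$.

\paragraph*{Organization of the paper.} Section \ref{setup} gathers notation and elementary facts. Section \ref{idea} explains the strategy and derives Theorem \ref{main} and Corollaries \ref{esd} and \ref{lyap} from two intermediate results. These are proved in Sections \ref{rot} and \ref{fund}. Theorem \ref{examples} is proved in Section \ref{check}. The Appendix contains the proofs of Corollaries \ref{graphs} and \ref{groups}, and the counterexample.

\section{Notation and basic properties}\label{setup}

\paragraph{Norms and Brown measure.} For a random matrix we write $\|X\|_{L^p}=(\E\|X\|_p^p)^{1/p}$. These norms satisfy H\"older's inequality. If $y$ belongs to a tracial $W^*$-probability space $(\mathcal A,\varphi)$, then $\log\det_\varphi y=\varphi(\log|y|)$. The Brown measure \cite{Brown} of $y$ is the compactly supported probability measure $\mu_y$ such that
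\[
\int\log|w-z|\,d\mu_y(w)=\log{\det}_\varphi(y-z),\qquad z\in\C .
\]
For a matrix, $\mu_y$ is the empirical eigenvalue distribution. We define $f_\eta(y)$ using $\varphi$ in place of $\tr$.

\paragraph{Moments.} The inverse of the solution of \eqref{model} satisfies
\[
dG_t^{-1}=\Big(\big(\textstyle\sum_iB_i^2-A\big)dt-\sum_iB_i\,dW^i_t\Big)G_t^{-1},
\]
and $\|\sum_iB_i^2\|\le1$ by \eqref{norm}. It\^o's formula and Gronwall's lemma give
\begin{equation}\label{mom}
\|XG_t\|_{L^2}^2\le e^{3t}\|X\|_2^2,\qquad \|G_t^{-1}\|_{L^2}^2\le e^{5t}.
\end{equation}

\paragraph{Regularized determinants.} For $0<\eta\le\eta'$,
\begin{equation}\label{mono}
0\le f_{\eta'}-f_\eta\le\log(\eta'/\eta).
\end{equation}
The singular values of $X$ and $X-I$ differ by at most $1$, so $|f_1(X)-\tr\log^+|X||\le1$. The quantity $\tr\log^+|X|=\frac1N\max_{p\ge0}\log\|\wedge^pX\|$ is subadditive under products and is at most $\|X\|_2$. Hence, for invertible $Y$,
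\begin{equation}\label{prod}
-2-\|Y^{-1}\|_2\le f_1(XY)-f_1(X)\le2+\|Y\|_2 .
\end{equation}

\paragraph{Plurisubharmonic functions.} Let $\cF$ be the set of Lipschitz plurisubharmonic functions on $M_N(\C)$. It contains $f_\eta$ for $\eta>0$. Indeed, by the Cauchy--Binet formula, $\det(|X-I|^2+\eta^2)$ is a sum of squared moduli of holomorphic functions of $X$.

Let $\xi$ be a centered complex Gaussian vector which is \emph{circular}, meaning that $e^{\ii\theta}\xi$ has the law of $\xi$ for all $\theta$. If $u$ is plurisubharmonic and $\E u(\xi)^+<\infty$, averaging over $\theta$ gives
\begin{equation}\label{submean}
\E u(\xi)\ge u(0).
\end{equation}
We also use the two-constants theorem \cite[Section 4.3]{Ransford}: if $u\le0$ is subharmonic near the closure of a plane domain and $u\le-M\le0$ on a part of the boundary, then $u(z)\le-M\omega(z)$, where $\omega(z)$ is the harmonic measure of that part seen from $z$.

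\paragraph{The circular Brownian motion.} Let $\tilde W^i$ be independent copies of the $W^i$, and define
\[
dG^\circ_s=G_s^\circ\sum_iB_i\,\frac{dW^i_s+\ii\,d\tilde W^i_s}{\sqrt2},\qquad G_0^\circ=I,\qquad T_sf(X)=\E f(XG^\circ_s).
\]
Then $\|G_s^\circ\|^2_{L^2}\le e^s$, and $(T_s)$ is an order-preserving semigroup that maps $\cF$ into itself. The It\^o and Stratonovich forms of this equation coincide. Let $Y_1,Y_2,\dots$ be independent copies of
\[
Y=\sum_i\xi_iB_i,
\]
where the $\xi_i$ are independent standard complex Gaussians. As $q\to\infty$, the product $\prod_{b=1}^q\exp(\sqrt{s/q}\,Y_b)$ converges in law to $G_s^\circ$ \cite[Chapter 4]{McKean}, and it stays bounded in $L^2$. Finally, by \eqref{norm} and the noncommutative Khintchine inequality \cite{Buchholz},
\begin{equation}\label{nck}
\|Y\|_{L^p}\le C\sqrt p\qquad(p\ge2),
\end{equation}
with an absolute constant $C$.

\section{Outline of the proof}\label{idea}

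By Girko's Hermitization method (see \cite{BC}), the difficulty is to bound the logarithm of a determinant from below. Since the $f_\eta$ are plurisubharmonic, we may replace the noise by any noise that gives smaller expectations to plurisubharmonic functions. We do this twice.

First, we append to $G_t$ a short circular Brownian motion, at a small price. This takes care of the drift and of the fact that the $W^i$ are real. The argument is a variant of the holomorphic rotation used in \cite{CKMYZ} for GUE matrices, combined here with a complex change of time.

\begin{proposition}\label{rotation}
There is an absolute constant $C_1$ such that the following holds. Let $0<t\le1$, $0<\sigma\le1/8$, $0<\varepsilon\le1$, $X\in M_N(\C)$ and $D=f_1(X)+C_1$. Then
\[
0\le D-\E f_\varepsilon(XG_t)\le(1+6\sigma)\Big(D-\E\big[(T_{2\sigma^2t}f_\varepsilon)(XG_t)\big]\Big).
\]
\end{proposition}

Second, we replace the circular Brownian motion by a random walk that we are free to steer. At each step we look at the left and right singular spaces $P,Q$ of the small singular values. We then move along a commutator that connects $Q$ to $P$. Each such step increases $f_\eta$ on average, and the total increase is bounded, so few small singular values can survive. Moving along commutators is the device of Chow's theorem \cite{Chow}, and the comparison is in the spirit of the theory of analytic martingales and Jensen measures \cite{BS}. The outcome is the following estimate.

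\begin{theorem}\label{fundamental}
There are absolute constants $C_0\in\mathbb N$ and $C$ such that the following holds with $K_n=2^{C_0n^2}$ and $\eta_n=K_n^{-10n}$. Under \eqref{norm} and $\mathrm H(n_0)$, for all $n\ge n_0$, $s\ge2/K_n$ and $\varepsilon>0$,
\[
T_sf_\varepsilon\ge f_{\eta_{n+1}}-\frac Cn\qquad\text{on }M_N(\C).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $t>1$, we condition on $G_{t-1}$ and absorb it into $X$. So assume $t\le1$. Let $n\ge\max(n_0,2)$ be so large that $n^{-8}t\ge1/K_n$, and take $\sigma=n^{-4}$. Put $u(\eta)=D-\E f_\eta(XG_t)$. The two results above give, for $0<\varepsilon\le1$,
\[
u(\varepsilon)\le(1+6n^{-4})\big(u(\eta_{n+1})+C/n\big).
\]
By \eqref{mom}, \eqref{mono} and \eqref{prod}, $u(\eta_{n+1})\le C+\log(1/\eta_{n+1})\le Cn^3$. Hence $u(\varepsilon)-u(\eta_{n+1})\le C/n$. Letting $\varepsilon\to0$, monotone convergence gives
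\[
\E\big[f_{\eta_{n+1}}(XG_t)-f_0(XG_t)\big]\le C/n .
\]
Since $\log(1/\eta_n)$ is a constant multiple of $n^3$, this proves the theorem for $\eta$ below a threshold depending on $n_0$ and $t$. The remaining values of $\eta$ follow from \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{esd}]
Put $y_N=X^NG^N_t$ and fix $z\ne0$. For $\eta>0$, convergence of moments gives $f_\eta(y_N/z)\to f_\eta(y/z)$ in probability. Theorem \ref{main}, applied conditionally on $X^N$, bounds $\E[f_\eta(y_N/z)-f_0(y_N/z)]$ uniformly in $N$. By Fatou's lemma, the same bound holds for $\E[f_\eta(y/z)-f_\varepsilon(y/z)]$ when $0<\varepsilon<\eta$, and therefore also for $\varepsilon=0$. Letting $\eta\to0$, we obtain $f_0(y_N/z)\to f_0(y/z)$ in probability. This is the convergence of determinants.

The potentials $U_N(z)=\int\log|w-z|\,d\mu_{y_N}(w)$ thus converge in probability at each $z\neq0$. On any disc, their $L^2$ norm is at most $C(1+\|y_N\|_2)$ by Schur's inequality $\int|w|^2d\mu_{y_N}\le\|y_N\|_2^2$, and this is bounded in probability. By Fubini's theorem and uniform integrability, $U_N$ converges to the potential of $\mu_y$ in $L^1_{\rm loc}$, in probability. It remains to take Laplacians.
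\end{proof}

\begin{proof}[Proof of Corollary \ref{lyap}]
Let $V,V':\C^p\to\C^N$ be isometries, and take $X=\zeta V'V^*$ with $\zeta>1$. By Theorem \ref{main} and \eqref{mom}--\eqref{prod}, $\E f_0(XG_1)\ge\frac pN\log\zeta-C$. Since $\det(I-XG_1)=\det(I_p-\zeta V^*G_1V')$, this reads $\E\log|\det(V^*G_1V'-\zeta^{-1})|\ge-CN$. Let $\zeta\to\infty$. The reverse Fatou lemma gives
\begin{equation}\label{transv}
\E\log|\det(V^*G_1V')|\ge-CN.
\end{equation}

Put $\Lambda(t)=\frac1N\E\log\|\wedge^pG_t\|$. This function is subadditive, and $\gamma=\frac1N(\gamma_1+\dots+\gamma_p)$ is both the limit and the infimum of $\Lambda(t)/t$. Write $G_{s+1+t}=GG'G''$ as a product of independent increments of durations $s$, $1$, $t$. Let the columns of $V$ be the top $p$ right singular vectors of $G$, and those of $V'$ the top $p$ left singular vectors of $G''$. Then
\[
\|\wedge^p(GG'G'')\|\ge\|\wedge^pG\|\;|\det(V^*G'V')|\;\|\wedge^pG''\|.
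\]
So \eqref{transv} gives $\Lambda(s+1+t)\ge\Lambda(s)+\Lambda(t)-C$. Iterating, we get $\Lambda(t)\le(t+1)\gamma+C$. Finally $\gamma\le\Lambda(1)\le C$ by \eqref{mom}.
\end{proof}

\section{Appending a circular noise}\label{rot}

This section proves Proposition \ref{rotation}. The bracket condition is not used.

For $a,b,c\in\C$, let $G(a,b,c)$ be the value at time $t$ of the solution, started at $I$, of
\[
dG=G\Big(aA\,ds+\sum_iB_i\big(b\,dW^i+c\,d\tilde W^i\big)\Big).
\]
The Picard iterates are polynomials in $(a,b,c)$, and they converge in $L^2$ locally uniformly. As in \eqref{mom}, $\|XG(a,b,c)\|_{L^2}\le C\|X\|_2$ when $|a|,|b|,|c|\le2$, with $C$ absolute. Let $G'$ be an independent copy of this family. For complex $\zeta$ with $|\zeta|\le1/2$, put
\[
a=1-\sigma^2-\zeta^2,\qquad F(\zeta)=G(a,\sqrt a,0)\,G'(1-a,\sigma,\zeta),\qquad \phi(\zeta)=\E f_\varepsilon(XF(\zeta)).
\]
Since $f_\varepsilon\in\cF$, approximation by the Picard iterates shows that $\phi$ is continuous and subharmonic near this disc. By \eqref{prod}, $\phi\le D$ if $C_1$ is large enough.

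If $\zeta$ is real, then $0<a<1$, and by Brownian scaling the two factors of $F(\zeta)$ are distributed as $G_{at}$ and $G_{(1-a)t}$. So $\phi$ is constant on the real diameter, where it equals $\E f_\varepsilon(XG_t)$. If $\zeta=\ii\sigma$, then $a=1$, and the two factors are distributed as $G_t$ and $G^\circ_{2\sigma^2t}$. So
\[
\phi(\ii\sigma)=\E\big[(T_{2\sigma^2t}f_\varepsilon)(XG_t)\big].
\]
In the upper half-disc, the semicircle has harmonic measure $\frac4\pi\arctan(2\sigma)\le3\sigma$ seen from $\ii\sigma$. The two-constants theorem, applied to $\phi-D$, gives
\[
D-\phi(\ii\sigma)\ge(1-3\sigma)\big(D-\phi(0)\big).
\]
Since $(1-3\sigma)^{-1}\le1+6\sigma$, the proposition follows.\qed

\section{The fundamental estimate}\label{fund}

We prove Theorem \ref{fundamental} in five steps. All constants in this section are absolute.

\paragraph*{Step 1.} We first show that the circular Brownian motion dominates products in which the same Gaussian matrix is used several times.

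\begin{lemma}\label{dom}
Let $r>0$ and $E=\prod_{a=1}^{\ell}\exp(\epsilon_arY_{j_a})$, where $\epsilon_a=\pm1$ and the indices $j_a$ may repeat. For $f\in\cF$ and $X\in M_N(\C)$,
\[
f(X)\le\E f(XE)\le T_{\ell^2r^2}f(X).
\]
In particular, $T_sf$ is nondecreasing in $s$.
\end{lemma}

\begin{proof}
The first inequality is \eqref{submean}. For the second, split each factor into $q$ equal ones, so that $E=\prod_{b=1}^{q\ell}\exp(\sum_iu_{b,i}B_i)$. The vectors $(u_{b,i})_b$ are circular Gaussian, and independent for different $i$. The covariance matrix of each has trace $\ell r^2/q$, so it is at most $\ell r^2/q$ times the identity. We can therefore add an independent circular Gaussian array $u'$ such that the entries of $u+u'$ are independent with variance $\ell r^2/q$. Applying \eqref{submean} to $u'$, conditionally on $u$, we get
\[
\E f(XE)\le\E f\Big(X\prod_{b=1}^{q\ell}\exp\big(\sqrt{\ell r^2/q}\;Y_b\big)\Big).
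\]
The right side tends to $T_{\ell^2r^2}f(X)$ as $q\to\infty$.
\end{proof}

\paragraph*{Step 2.} We apply this to iterated group commutators. Define
\[
E_1(r)=e^{rY_1},\qquad E_m(r)=e^{rY_m}E_{m-1}(r)\,e^{-rY_m}E_{m-1}(r)^{-1}.
\]
This is a product as in Lemma \ref{dom}, of length $\ell_m\le4^m$. By induction on $m$, its Taylor series in $r$ begins with $I+r^mL_m$, where $L_m=[Y_m,[\dots,[Y_2,Y_1]\dots]]$. By independence,
\begin{equation}\label{variance}
\|PL_mQ\|_{L^2}^2=\Sigma_m(P,Q).
\end{equation}
Expanding the exponential and using \eqref{nck}, we have $\|e^{rY}\|_{L^p}\le1+C|r|\sqrt p$ for complex $r$ with $|r|\sqrt p\le1$. H\"older's inequality with $p=3\ell_m$ then gives $\|E_m(r)\|_{L^3}\le2$ for $|r|\le c\,8^{-m}$. By Cauchy's estimates, the $j$-th Taylor coefficient of $E_m$ has $L^3$ norm at most $2(8^m/c)^j$. Hence, if $C_0$ is large enough, then for all $m\le n$ and $0<r\le1/K_n$,
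\begin{equation}\label{taylor}
\ell_m\le K_n,\qquad \|L_m\|_{L^3}\le K_n,\qquad \|E_m(r)-I-r^mL_m\|_{L^3}\le K_nr^{m+1}.
\end{equation}
We also take $C_0$ so large that $K_n\ge\max(2^{13},\,n^4,\,e^{n^2},\,4+10n\log K_n)$ for all $n\geq 1$.

\paragraph*{Step 3.} Next we estimate the gain in one step. Fix $n\ge n_0$, and write $K=K_n$ and $\eta=\eta_n$. For $X\in M_N(\C)$, put $M=X-I$ and
\[
P=\mathbf 1_{[0,\eta^2]}(MM^*),\qquad Q=\mathbf 1_{[0,\eta^2]}(M^*M),\qquad \nu(X)=\tr P=\tr Q .
\]
If $\nu(X)\ge n^{-4}$, let $m=m(X)\le n$ be the least integer with $\Sigma_m(P,Q)\ge e^{-n^2}$. It exists by \eqref{H}. Define $r=r(X)>0$ by $r^m=\eta K^{-6}$. Note that $r\le\eta^{1/n}=K^{-10}$.

\begin{lemma}\label{gain}
If $\nu(X)\ge n^{-4}$, then $\E f_\eta(XE_m(r))\ge f_\eta(X)+K^{-15}$.
\end{lemma}

\begin{proof}
Put $\Delta=E_m(r)-I$, $\cR=(M^*M+\eta^2)^{-1/2}$, $\tilde\cR=(MM^*+\eta^2)^{-1/2}$, and
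\[
\alpha=\tilde\cR X\Delta M^*\tilde\cR,\qquad \beta=\eta\,\tilde\cR X\Delta\cR .
\]
From $M^*\tilde\cR^2M+\eta^2\cR^2=I$ we get
\[
\tilde\cR\big[(M+X\Delta)(M+X\Delta)^*+\eta^2\big]\tilde\cR=(I+\alpha)(I+\alpha)^*+\beta\beta^* .
\]
The matrix $\alpha$ is an entire function of the Gaussian coordinates that vanishes at the origin. So $\E\log|\det(I+\alpha)|\ge0$ by \eqref{submean}, and in particular $I+\alpha$ is almost surely invertible. With $\beta'=(I+\alpha)^{-1}\beta$, taking determinants gives
\[
\E f_\eta(XE_m(r))-f_\eta(X)\ge\tfrac12\,\E\tr\log(I+\beta'\beta'^*).
\]
Let $q\le N\|\alpha\|_3^3$ be the number of singular values of $\alpha$ larger than $1$. Then the singular values, in decreasing order, satisfy $s_{q+1}(I+\alpha)\le2$, hence $s_{j+q}(\beta)\le2s_j(\beta')$. Moreover
\[
\tfrac12\log(1+s^2/4)\ge\tfrac1{10}\min(s^2,1)\qquad\text{and}\qquad \min(s^2,1)\ge s^2-s^3 .
\]
It follows that
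\begin{equation}\label{ab}
\E f_\eta(XE_m(r))-f_\eta(X)\ge\tfrac1{10}\big(\|\beta\|_{L^2}^2-\|\beta\|_{L^3}^3-\|\alpha\|_{L^3}^3\big).
\end{equation}

We have $\|\tilde\cR X\|\le\|\tilde\cR M\|+\|\tilde\cR\|\le2/\eta$, while $M^*\tilde\cR$ and $\eta\cR$ are contractions. By \eqref{taylor}, $\|\Delta\|_{L^3}\le2Kr^m$. So
\[
\|\alpha\|_{L^3},\ \|\beta\|_{L^3}\le4K^{-5}.
\]
In the other direction, $\tilde\cR^2\ge P/(2\eta^2)$, $\cR^2\ge Q/(2\eta^2)$ and $\|PX-P\|\le\eta$. Using \eqref{variance} and \eqref{taylor}, we find
\[
\|\beta\|_{L^2}\ge\frac{\|P\Delta Q\|_{L^2}-\eta\|\Delta\|_{L^2}}{2\eta}\ge\frac{r^m}{2\eta}\big(K^{-1}-Kr-2K\eta\big)\ge\frac{K^{-7}}4 .
\]
The right side of \eqref{ab} is thus at least $\frac1{10}(K^{-14}/16-128K^{-15})\ge K^{-15}$.
\end{proof}

\paragraph*{Step 4.} Consider the following Markov chain, started at $X_0=X$. If $\nu(X_j)\ge n^{-4}$, let $X_{j+1}=X_jE_{m}(r)$ with $m=m(X_j)$, $r=r(X_j)$ and fresh Gaussian matrices. Otherwise let $X_{j+1}=X_j$. Let $X'$ be the state after $K^{17}$ steps.

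Since $\ell_m^2r^2\le K^{-18}$, Lemma \ref{dom} shows that the transition operator $\mathcal K$ satisfies $f\le\mathcal Kf\le T_{K^{-18}}f$ for $f\in\cF$. We can iterate this, because $\mathcal K$ preserves order and $T_s$ preserves $\cF$. We get
\begin{equation}\label{sandwich}
f(X)\le\E f(X')\le T_{1/K}f(X),\qquad f\in\cF .
\end{equation}
Let $p=\mathbb P(\nu(X')\ge n^{-4})$. The set $\{\nu<n^{-4}\}$ is absorbing, so at each step the chain is outside it with probability at least $p$. By Lemma \ref{gain}, \eqref{sandwich}, \eqref{mono} and \eqref{prod},
\[
pK^{2}\le\E f_\eta(X')-f_\eta(X)\le T_{1/K}f_1(X)-f_1(X)+\log(1/\eta)\le4+10n\log K\le K .
\]
Hence $p\le1/K\le n^{-4}$, and
\begin{equation}\label{few}
\E\,\nu(X')\le2n^{-4}.
\end{equation}

\paragraph*{Step 5.} It remains to sum over the scales. The quantity
\[
\frac12\log\frac{s^2+\eta_{n+1}^2}{s^2+\eta_{n+2}^2}
\]
is at most $\log(\eta_{n+1}/\eta_{n+2})\le Cn^2$ for all $s\ge0$, and at most $(\eta_{n+1}/\eta_n)^2\le n^{-2}$ for $s>\eta_n$. So \eqref{sandwich} and \eqref{few} give
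\[
f_{\eta_{n+1}}(X)\le\E f_{\eta_{n+1}}(X')\le\E f_{\eta_{n+2}}(X')+\frac C{n^2}\le T_{1/K_n}f_{\eta_{n+2}}(X)+\frac C{n^2}.
\]
This holds for all $X$ and all $n\ge n_0$. We iterate it until the regularization parameter falls below $\varepsilon$. The times add up to at most $\sum_{j\ge n}1/K_j\le2/K_n$, and the errors to at most $C/n$. Since $T_sf_\varepsilon$ is nondecreasing in $s$ and in $\varepsilon$, Theorem \ref{fundamental} is proved.\qed

\section{Checking the bracket condition}\label{check}

This section proves Theorem \ref{examples}. In case (a), summing over orthonormal bases of the ranges of $P$ and $Q$ gives $\Sigma_1(P,Q)\ge c\tr P\tr Q$, which is enough.

\subsection{Expander graphs}

Let $e_{xy}$ be the matrix units. The sums $\Sigma_m$ depend on the noise only through the tensor $\sum_iB_i\otimes\overline{B_i}$, which here equals $\sum_{x,y}\mathsf P(x,y)\,e_{xy}\otimes e_{xy}$. So we may compute them with the family $\sqrt{\mathsf P(x,y)}\,e_{xy}$.

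If a walk $x_0,\dots,x_m$ does not return to $x_0$, then $[e_{x_mx_{m-1}},[\dots,[e_{x_2x_1},e_{x_1x_0}]\dots]]=e_{x_mx_0}$. Let $\mathsf F_m(y,x)$ be the probability that the random walk from $y$ is at $x$ at time $m$ without having returned to $y$. Then
\[
\Sigma_m(P,Q)\ge\frac1N\sum_{x,y}\mathsf F_m(y,x)P_{xx}Q_{yy}.
\]
Decomposing at the last visit to $y$ gives $\mathsf P^n(y,x)\le\sum_{m=1}^n\mathsf F_m(y,x)$ for $x\ne y$. For $x=y$ we have $\mathsf P^n(x,x)\le1/d=\mathsf P(x,x)$. Therefore
\[
\Sigma_1(P,Q)+\sum_{m=1}^n\Sigma_m(P,Q)\ge\frac1N\sum_{x,y}\mathsf P^n(y,x)P_{xx}Q_{yy}\ge\tr P\tr Q-\kappa^n .
\]
This implies \eqref{H} for $n\ge n_0(\kappa)$.

\subsection{Quantum expanders}

The spectral gap says that long products of generators connect any two subspaces. We have to do the same with commutators. To turn commutators into products, we cut with three disjoint spectral windows. In Steps 2 to 4, constants depend only on $(\Gamma,S,\kappa,C_2)$.

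\paragraph*{Step 1.} We claim that there are $c>0$, $N_0$ and a finite set of self-adjoint elements of $\C\Gamma$ with the following property. For every quantum $\kappa$-expander $\pi$ of dimension $N\ge N_0$, the image $x$ of one of these elements has at least $cN$ eigenvalues in each interval $(a-\frac14,a+\frac14)$, $a=1,2,3$.

Enumerate the self-adjoint elements $x_1,x_2,\dots$ with coefficients in $\mathbb Q(\ii)$. If the claim fails, there are quantum $\kappa$-expanders $\pi_j$ of dimension at least $j$ such that, for each $i\le j$, one of the three intervals has mass less than $1/j$ for $\pi_j(x_i)$. Along a subsequence, $\tr\circ\,\pi_j$ converges to a trace $\varphi$ on $\Gamma$. Let $\mathcal M$ be its von Neumann algebra. For each $i$, the spectral measure of $x_i$ in $\mathcal M$ vanishes on one of the three intervals.

If $\gamma,\gamma'$ are independent products of $l$ uniform elements of $S$, then for any unitary representation $\pi$ of dimension $N$,
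\begin{equation}\label{char}
\E|\tr\pi(\gamma^{-1}\gamma')|^2=N^{-2}\Tr(\Phi^{2l}).
\end{equation}
For a quantum $\kappa$-expander this is at most $N^{-2}+\kappa^{2l}$, so $\E|\varphi(\gamma^{-1}\gamma')|^2\le\kappa^{2l}$. On the other hand, two independent and identically distributed unit vectors in dimension $d$ have mean squared inner product at least $1/d$. So $\mathcal M$ is infinite-dimensional, and it contains a self-adjoint element with spectrum $\{1,2,3\}$. Any $x_i$ close enough to this element in $L^2(\varphi)$ charges all three intervals. This contradiction proves the claim.

Choose smooth functions $0\le\chi_a\le1$, equal to $1$ on $(a-\frac14,a+\frac14)$ and supported in $(a-\frac13,a+\frac13)$. Put $p_a=\chi_a(x)$. Then $p_ap_b=0$ for $a\ne b$, and $\tr p_a^j\ge c$ for all $j\ge1$. We now fix $R$ so large that the elements of our finite set and their squares are supported in $S^R$, and that $\epsilon=\kappa^R$ is small enough in terms of $c$ for Step 3.

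\paragraph*{Step 2.} Let $\mathcal H$ be the set of real and imaginary parts of the $\pi(s)$, $s\in S$. Call a \emph{move} any of the linear maps
\[
L\mapsto[\pi(\gamma),L],\qquad L\mapsto p_aLp_b,\qquad L\mapsto e^{\ii\theta h}Le^{-\ii\theta h},
\]
where $\gamma\in S^R$, $a\ne b$, $h\in\mathcal H$ and $\theta\in[-1,1]$. Let $\tr P,\tr Q\ge n^{-4}$, with $n$ large. We claim that it suffices to find a matrix $L$, obtained from some $\pi(\gamma)$, $\gamma\in S^R$, by $O(\log n)$ moves, such that
\begin{equation}\label{goal}
\|PLQ\|_2\ge n^{-O(1)}.
\end{equation}

The map $(s,s')\mapsto(s-s',s^2-s'^2)$ sends the diagonal to the origin and is a diffeomorphism off the diagonal. So, for $a\ne b$, $\chi_a(s)\chi_b(s')=\psi(s-s',s^2-s'^2)$ with $\psi\in C_c^\infty(\mathbb R^2)$. The second move is therefore $\psi(\ad_x,\ad_{x^2})$, a smooth function of two commuting self-adjoint operators on $(M_N(\C),\|\cdot\|_2)$. The third move is $\exp(\ii\theta\ad_h)$.

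Truncate the Chebyshev expansions of these functions at degree $\lceil\sqrt n\rceil$. This changes each move by $O(n^{-j})$ in operator norm, for every fixed $j$, and the resulting polynomials have coefficients of total size $e^{O(\sqrt n)}$. Moves have norm at most $2$, so $L$ changes by $O(n^{-j})$ in $\|\cdot\|_2$, again for every $j$. Now expand $x$, $x^2$, $h$ and $\pi(\gamma)$ in terms of the $B_i$. The modified matrix takes the form $\sum_Jc_JB_J$, with $|J|=O(\sqrt n\log n)$ and $\sum_J|c_J|\le e^{O(\sqrt n\log n)}$. By \eqref{goal}, one of these words has $\|PB_JQ\|_2\ge e^{-O(\sqrt n\log n)}$. This gives \eqref{H}.

\paragraph*{Step 3.} Let $l=2j+1$, and let $w_1,\dots,w_l$ be the images under $\pi$ of independent products of $R$ uniform elements of $S$. Put
\[
L_0=p_1w_l\,p_2w_{l-1}\,p_1\cdots p_2w_2\,p_1w_1\,p_3^{\,l}.
\]
This matrix is obtained from $w_1$ by $2l-1$ moves, because $p_b[w,L]p_3=p_bwLp_3$ whenever $p_bL=0$.

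We work in the real Hilbert space of Hermitian matrices, with inner product $\tr(XY)$. Let $\Psi=\Phi^R$ and $\mathcal C_aX=p_aXp_a$. The $\mathcal C_a$ are positive contractions, and $\Psi$ is within $\epsilon$ of the projection $X\mapsto\tr(X)I$. For projections $P',Q'$,
\[
\E\|P'L_0Q'\|_2^2=\big\langle P',\ \mathcal C_1^{1/2}\,\mathcal T^j\,\mathcal C_1^{1/2}\,\Psi\,\mathcal C_3^{\,l}\,Q'\big\rangle,\qquad \mathcal T=\mathcal C_1^{1/2}\Psi\,\mathcal C_2\Psi\,\mathcal C_1^{1/2}.
\]
The self-adjoint operator $\mathcal T$ is within $2\epsilon$ of the rank-one operator $X\mapsto\tr(p_2^2)\tr(p_1X)\,p_1$, whose norm is at least $c^2$. For $\epsilon$ small, $\mathcal T$ thus has a simple top eigenvalue $\varrho\ge c^2/2$, with a unit eigenvector $u$ such that $\tr(p_1u)\ge c/2$. Its other eigenvalues have modulus at most $\varrho/2$. Set $v=\mathcal C_1^{1/2}u$ and $v'=\mathcal C_3^{\,l}\Psi v$. Then
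\begin{equation}\label{vv}
\|v\|_2,\|v'\|_2\le1,\qquad \tr v\ge c/2,\qquad \tr v'\ge c\tr v-\epsilon\ge c^2/4,
\end{equation}
and
\begin{equation}\label{PF}
\E\|P'L_0Q'\|_2^2\ge\varrho^j\big(|\tr(P'v)\tr(Q'v')|-2^{-j}\big).
\end{equation}

\paragraph*{Step 4.} We look for a product $U$ of $O(\log n)$ factors $e^{\ii\theta h}$ such that
\begin{equation}\label{both}
|\tr(U^*PUv)\,\tr(U^*QUv')|\ge n^{-C_3}.
\end{equation}
Only \eqref{vv} will be used, so the constants do not depend on $j$.

Since $\|h\|\le1$, we have $\|e^{\ii h}Xe^{-\ii h}-X\|_2\ge\frac12\|[h,X]\|_2$. So the average of the conjugations by $e^{\ii\theta h}$, over $h\in\mathcal H$ and $\theta\in\{0,\pm1\}$, inherits a uniform spectral gap from $\Phi$. Consequently there are products $U_0,U_1$ of $O(\log n)$ such factors with
\[
\tr(U_0^*PU_0v)\ge n^{-5},\qquad \tr(U_1^*QU_1v')\ge n^{-5}.
\]
For $\zeta\in\C$, let $U_i(\zeta)$ be obtained from $U_i$ by multiplying all exponents by $\zeta$. Put $U(\zeta)=U_0(1-\zeta)U_1(\zeta)$ and
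\[
F_0(\zeta)=\tr\big(U(\zeta)^{-1}PU(\zeta)v\big),\qquad F_1(\zeta)=\tr\big(U(\zeta)^{-1}QU(\zeta)v'\big).
\]
These entire functions are bounded by $n^C$ for $|\zeta|\le4$. The subharmonic functions $u_i=\log|F_i|/\log n-C$ are then nonpositive there, and $u_0(0),u_1(1)\ge-C-5$. By the Poisson inequality, each has mean at least $-3(C+5)$ on the circle $|\zeta|=2$. Apply the two-constants theorem to $u_0+u_1$ in the disc $|\zeta|<3$ slit along $[0,1]$. The slit has harmonic measure bounded below on $|\zeta|=2$, so $\max_{[0,1]}(u_0+u_1)\ge-C'$. This proves \eqref{both}, with $U=U(\zeta)$ for some $\zeta\in[0,1]$.

Finally, take $j=O(\log n)$ with $2^{-j}\le n^{-C_3}/2$, and use \eqref{PF} with $P'=U^*PU$ and $Q'=U^*QU$. For some value of $w_1,\dots,w_l$, the matrix $L=UL_0U^*$ satisfies \eqref{goal}. This completes the proof of Theorem \ref{examples}.\qed

\section{Appendix}

\subsection{Proof of Corollary \ref{graphs}}

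After a change of time, $\lambda=1$. By Corollary \ref{esd} and Theorem \ref{examples}(b), only convergence in $*$-distribution has to be checked. We have
\[
G_t=e^{-(\lambda-\tau)t/2}\sum_{n\ge0}\ii^n\int_{0<s_1<\dots<s_n<t}dZ_{s_1}\cdots dZ_{s_n}.
\]
By Wick's formula, the expectation of a product of normalized traces of words in $G_t,G_t^*$ is a sum over pairings of the increments. Each term is a scalar weight times a graph factor. The weights do not depend on the graph. They are absolutely summable, by comparison with the moments of a scalar geometric Brownian motion.

For a single trace and $q$ pairs, the pairing glues a $2q$-gon into a connected graph with $q$ edges and $v$ vertices. The graph factor is $N^{-1}d^{-q}$ times the number of homomorphisms from this graph to the expander. For a noncrossing pairing the glued graph is a tree, and the factor equals $1$. Otherwise $v\le q$, and the factor is at most $d^{v-1-q}\le1/d$. Likewise, a pairing that connects two traces has a factor at most $1/N$.

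So each $*$-moment has variance $O(1/N)$, and its mean is within $O(1/d)$ of a number that does not depend on the graph. The complete graph gives the model \eqref{DHK}, so this number is the corresponding $*$-moment of $g_{\lambda,\tau}(t)$ by \cite[Theorem 3.2]{BCC}.\qed

\subsection{Proof of Corollary \ref{groups}}

Solve the equation in $\ell^2(\Gamma)$ by Picard iteration. The $n$-th increment is supported in a ball of radius $O(n)$, and its squared $\ell^2$ norm has mean at most $C^n/n!$. Balls grow at most exponentially, so the series converges in $\ell^1(\Gamma)$ almost surely. It follows by dominated convergence that $\pi_N(g_t)\to g_t$ in $*$-distribution, almost surely.

Each irreducible component $\rho$ of $\pi_N$ is a quantum $\kappa$-expander. After a change of time independent of $\rho$, we have $\rho(g_t)=\rho(g_0)G_t$, where $G$ satisfies \eqref{model} and \eqref{norm}. If $\dim\rho\ge N_0$, Theorems \ref{examples}(c) and \ref{main} apply with uniform constants. The estimate of Theorem \ref{main} passes to direct sums, and it is all that the proof of Corollary \ref{esd} uses. So it remains to show that the components of dimension less than $N_0$ occupy a vanishing fraction of the space.

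If $\rho,\rho'$ are inequivalent components realized on the same $\C^d$, the gap gives
\[
\Big\|\frac1{|S|}\sum_{s\in S}\rho(s)\rho'(s)^*\Big\|_2\le\kappa .
\]
Hence $\max_s\|\rho(s)-\rho'(s)\|\ge1-\kappa$. By compactness of $U(d)^S$, the number of inequivalent small components is bounded independently of $N$.

Next, if $m_\rho$ are the multiplicities, then $\sum_\rho m_\rho^2$ is the dimension of the commutant, which is at most $\Tr(\Phi^{2l})$. By \eqref{char},
\[
\limsup_{N\to\infty}\sum_\rho\Big(\frac{m_\rho}{\dim\pi_N}\Big)^2\le\mathbb P(\gamma=\gamma').
\]
The right side tends to $0$ as $l\to\infty$, because $\Gamma$ is infinite. So $\max_\rho m_\rho=o(\dim\pi_N)$, which completes the proof.\qed

\subsection{The qualitative bracket condition is not enough}\label{counter}

Let $V=\sum_{j<N}e_{j,j+1}$ be the nilpotent shift. Take $A=0$ and $(B_1,B_2,B_3)=\frac12(V,V^*,e_{11})$. Since $[e_{1j},V]=e_{1,j+1}$ for $j<N$, and similarly for the adjoints, these matrices generate $\mathfrak{gl}_N(\C)$. The Picard series converges in norm, uniformly in $N$, and $V$ differs from the cyclic shift by a matrix of rank one. So $VG_t$ converges in $*$-distribution to the random function
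\[
y(\zeta)=\zeta\exp\Big(\tfrac12\zeta W^1_t+\tfrac12\bar\zeta W_t^2-\tfrac t8(\zeta^2+\bar\zeta^2)\Big)
\]
on the unit circle. The mean of $\log|y|$ over the circle is zero, so $\int|w|^2d\mu_y\ge1$ by Jensen's inequality.

Now conjugate by $\operatorname{diag}(2^j)$, as in the Hatano--Nelson model \cite{HN}. This turns $VG_t$ into $\frac12VG'_t$, where $G'$ is driven by $(\frac14V,V^*,\frac12e_{11})$. By Schur's inequality,
\[
\E\int|w|^2d\mu_{VG_t}\le\tfrac14\|G'_t\|_{L^2}^2\le\tfrac14e^{2t}.
\]
For $t\le1/2$ this is less than $1$. By Fatou's lemma, $\mu_{VG_t}$ does not converge to $\mu_y$ in probability.

\end{document}
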